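# Minor testing and disjoint paths in logarithmic space and in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that whether $H$ is a minor of an $n$-vertex graph can be decided in space $f(H)+O(\log n)$, and also in time $f(H)\cdot n$. Hence every minor-closed graph class is in L and has a linear-time membership test. For every fixed $k$, the undirected $k$-Disjoint Paths problem is likewise in L and solvable in linear time. All algorithms are deterministic.

## 1. Introduction

Write $H\preceq G$ if $H$ is a minor of $G$. The input graph $G$ has $n$ vertices and $m$ edges. The $k$-Disjoint Paths problem asks for vertex-disjoint paths joining $k$ given pairs of distinct terminals.

**Previous time bounds.** Robertson and Seymour [23] solved both problems in cubic time, and Kawarabayashi, Kobayashi and Reed [15] in quadratic time. The best general bounds are $f(H)\,n^{1+o(1)}$ and $f(k)\,(n+m)^{1+o(1)}$, due to Korhonen, Pilipczuk and Stamoulis [19]. Linear time was known in special cases, such as planar $H$ (see [18]) and disjoint paths on a fixed surface (see [9]). In July 2026, Korhonen, Lokshtanov and Saurabh [18] recorded linear-time minor testing as open.

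**Previous space bounds.** Logspace algorithms were known for $k=1$ [22], for both problems on graphs of bounded treewidth and hence for planar $H$ [12], and for recognizing graphs of bounded genus [13]. Logspace decompositions were known for graphs excluding $K_5$ or $K_{3,3}$ [11]. Space $f(H)+O(\log n)$ was known when $H$ is a path [8], and 2-Disjoint Paths was known to be in NC [16]. To my knowledge, neither problem was known to be in L, or even in NC, for every fixed $H$ or $k$.

**Theorem 1.** There are a computable function $f$, an absolute constant $C$, and two algorithms that, given $G$ and $H$, decide whether $H\preceq G$:

- (a) one uses space $f(H)+C\log n$;
- (b) the other uses time $f(H)\cdot n$ on a word RAM.

**Theorem 2.** For every fixed $k$, the $k$-Disjoint Paths problem can be decided (a) in space $O(\log n)$ and, by another algorithm, (b) in time $O(n+m)$.

Three consequences follow.

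- Every minor-closed class is in L and is recognizable in linear time, by the Graph Minor Theorem [24].
- "Treewidth at most $k$" and "pathwidth at most $k$" are decidable in space $f(k)+O(\log n)$, because their obstruction sets are computable [21].
- Testing for a fixed topological minor is in L. Enumerate the branch vertices and their neighbours in the subdivision, and apply Theorem 2(a).

**Method and credit.** We start from the idea behind the embedding algorithms of H. Chen and Müller [7]. They never store the vertices of the pattern. Instead, they enumerate short colour-coding seeds and explore the graph defined by each seed with Reingold's reversible walk. Every seed gives a sound answer, so only one seed needs to succeed.

We apply this scheme repeatedly to compress the input. A seed of $O(\log r)$ bits cuts the graph into small pieces, and each piece is replaced by a smallest equivalent one. Every seed preserves the answer. If $H\not\preceq G$, some seed shrinks the graph by a factor $r$. This uses the bound of Baste, Sau and Thilikos [3] on the size of equivalent graphs. A single reversibly moving pebble simulates all $O(\log n/\log r)$ rounds, with $O(\log r)$ bits of stack per round.

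Several other ideas are borrowed:

- The cutting step is a random-walk partition oracle, as in [20].
- Its analysis uses an entropy inequality as in [4], sampling as in [6], and a universal table of walks as in [1].
- Grouping similar components that are close in adjacency lists goes back to [5].
- Lemma 5 is the Cook–Mertz technique [10].
- Eliminating clique minors behind small cuts follows [23, 19].

## 2. Tools

Graphs are finite and simple. For a vertex set $A$, let $\partial A$ be the set of vertices outside $A$ with a neighbour in $A$. A *model* of a graph is its family of disjoint connected branch sets.

A set $A$ *holds* a clique model if it contains an entire branch set. In that case $A$ contains every branch set that avoids $\partial A$.

Besides Reingold's theorem that undirected connectivity is in L [22], we use four known results.

**Fact A** (sparsity [25] and separators [2]). There is a computable $d=d(H)$ such that every $H$-minor-free graph on $\nu$ vertices has two properties. It is $d$-degenerate, so it has at most $d\nu$ edges. For every $0<\eta\le1$, one can delete at most $\eta\nu$ vertices so that every component has at most $d/\eta^2$ vertices.

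Two graphs containing a common labelled *boundary* $B$ are *compatible* if they induce the same graph on $B$. In a union $F\cup P$ of boundaried graphs, only boundary vertices are shared. Compatible graphs $P,R$ are *$h$-equivalent* if, for every compatible $F$, the graphs $F\cup P$ and $F\cup R$ have the same minors with at most $h$ vertices and at most $h$ edges.

**Fact B** ([3, Theorem 31]; see [26] for the computable form). There is a computable $f_0$ with the following property. If $B\neq\emptyset$, and $R$ is $K_q$-minor-free and has the fewest vertices in its $h$-equivalence class, then $|V(R)|\le f_0(q,h)|B|$.

**Fact C** ([23]; see [14, Section 6.1]). There is a nondecreasing function $g$ with the following property. Let $Z\subseteq V(G)$, and let $\mu$ be a clique model with at least $g(|Z|)$ branch sets. Suppose no set $A$ disjoint from $Z$ with $|\partial A|<|Z|$ holds $\mu$. Then $G$ has a $K_{|Z|}$-model *rooted at $Z$*, meaning that each branch set contains exactly one vertex of $Z$.

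**Fact D** (Korhonen [17]). For fixed $\kappa$, one can compute in time $O(n+m)$ a tree decomposition with two properties. Adjacent bags share fewer than $\kappa$ vertices. Any two $\kappa$-subsets of the same bag are joined by $\kappa$ disjoint paths. (The second property is $(\kappa,\kappa)$-unbreakability, restated using Menger's theorem.)

Adding a universal vertex to both $G$ and $H$ does not change whether $H\preceq G$. We may assume $H$ is nonempty and do this three times. Thus, **until Section 5, $H$ is connected and has minimum degree at least 3.**

For graphs $P,R$ with boundary $B$, write $P\sim R$ if
$$H\preceq F\cup P\iff H\preceq F\cup R$$
for every $F$ with boundary $B$, compatible or not.

**Lemma 1.** Given $(P,B)$, one can compute a graph $\operatorname{rep}(P,B)\sim P$ with at most $|V(P)|$ vertices, in space polynomial in $|V(P)|+|V(H)|$. If $H\not\preceq P$, this graph has at most $c|B|$ edges, where $c=c(H)$ is computable.

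*Proof.* Among the graphs $R\sim P$ with at most $|V(P)|$ vertices, choose the lexicographically first with the fewest edges.

To test $P\sim R$, it suffices to try graphs $F$ with at most $|B|+|V(H)|$ vertices. Indeed, take a smallest $F$ with, say, $H\preceq F\cup P$ and $H\not\preceq F\cup R$, and fix a model. Every vertex of $F-B$ is a whole branch set, since otherwise we could delete it or contract it into a neighbour in its branch set. Exhaustive search therefore takes polynomial space.

Now suppose $H\not\preceq P$. If $B=\emptyset$, then $P\sim\emptyset$, because $H$ is connected. Otherwise, put $q=|V(H)|$ and $h=q^2$, and let $R$ be a smallest graph $h$-equivalent to $P$. Gluing with $P[B]$ shows that $R$ excludes $H$, and hence $K_q$. By Facts A and B, it has at most $d f_0(q,h)|B|$ edges.

It remains to see that $R\sim P$. Given any $F$, subdivide its edges inside $B$ and then add the edges of $P[B]=R[B]$. This makes $F$ compatible. In $F\cup P$ and $F\cup R$, it only subdivides edges or adds two-edge paths parallel to edges. Neither operation affects minors of minimum degree at least 3. ∎

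**Lemma 2 (colour coding).** Let $q\le N$ be powers of two. There is a family of sets $Y\subseteq\{0,1\}^b$, indexed by seeds of $O(\log bN)$ bits, with membership decidable in space $O(\log bN)$, such that for a random seed
$$\Pr[u\in Y]=\frac1q,\qquad \Pr[Y\cap A=\emptyset]\le\frac{2q}{|A|}\tag{1}$$
for every string $u$ and every set $A$ with $1\le|A|\le N$.

*Proof.* Take the smallest field of characteristic two with at least $bN$ elements, and regard $u$ as a polynomial of degree less than $b$. A seed is a triple $(y,a,a')$ of field elements. The colour of $u$ is the first $\log q$ bits of $a\,u(y)+a'$, and $Y$ is the set of strings of colour zero.

Each colour is uniform. Distinct polynomials agree at $y$ with probability at most $1/N$, and otherwise their colours are independent. So $|Y\cap A|$ has mean $|A|/q$ and variance at most $|A|/q+|A|^2/(Nq)\le2|A|/q$. Apply Chebyshev's inequality. ∎

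## 3. One round of compression

### 3.1 Maps and walks

A *map* $\mathcal M=(X,\sigma,\alpha)$ consists of a set $X$ of *cells*, a permutation $\sigma$ of $X$, and an involution $\alpha$ of $X$. Cells are binary strings of a common length, ordered lexicographically.

The *vertices* are the cycles of $\sigma$, which should be viewed as cyclic adjacency lists. The *edges* are the 2-cycles of $\alpha$. Fixed points of $\alpha$ are dummy entries. Let $G(\mathcal M)$ be the underlying simple graph.

For a set $S$ of vertices, let $\sigma_S$ fix the cells of $S$ and agree with $\sigma$ elsewhere. The *$S$-bridges* are the orbits of $\langle\sigma_S,\alpha\rangle$. A bridge is one of the following:

- the cells of a component of $G(\mathcal M)-S$, together with their $\alpha$-images;
- a set $\{x,\alpha x\}$ of cells on vertices of $S$.

The *attachments* of a bridge are the vertices of $S$ that have a cell in it.

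Let $r$ be a power of two with $r\ge r_0(H)$. Here $r_0(H)\ge|V(H)|$ is a computable power of two, large enough for the estimates below. Put
$$D=r^4,\qquad T=D^5,\qquad M=D^{18},\qquad N=D^{23}.$$

Given permutations $\pi,\alpha$, a word over the three letters $\{1,\pi,\alpha\}$ defines a walk from any point. A *table* is a list of $N$ words of length $T$.

A table is *good* if the following holds for every pair of permutations of at most $M$ points, every starting point and every $t\le T$. The distribution of the endpoints of its $N$ length-$t$ prefixes is within total variation distance $D^{-2}$ of the endpoint distribution for a uniformly random word of length $t$.

Good tables exist. Up to renaming points, there are $\exp(O(M\log M))$ choices of permutations, starting point, time and target subset. By Hoeffding's inequality, a random table fails for each choice with probability at most $2\exp(-2N/D^4)=2\exp(-2MD)$.

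### 3.2 The round

A round uses a table and *advice*. The advice consists of a time $t<T$ and three seeds from Lemma 2. These define a set $Y_1\subseteq X\times[N]$ with $q=N/D$, and sets $Y_2,Y_3\subseteq X$ with $q=r^2$.

**Step 1: cut.** A vertex is *heavy* if it has more than $D$ cells. Let $S_0$ be the set of heavy vertices, and put $\pi=\sigma_{S_0}$. The length-$t$ prefixes in the table define permutations $w_1,\dots,w_N$ of $X$. Set
$$A(x)=\{(z,j):1\le j\le|\{i:w_ix=z\}|\},\qquad \lambda(x)=A(x)\cap Y_1.$$
Thus $|A(x)|=N$. Call $x$ *bad* if $\lambda(x)$ is empty or differs from $\lambda(\pi x)$ or from $\lambda(\alpha x)$.

Let $S$ consist of the heavy vertices and the vertices with a bad cell. From now on, "bridge" means $S$-bridge. Every bridge $Q$ and every $x\in Q$ satisfy
$$|Q|\le N,\qquad Q\subseteq\{x,\alpha x\}\cup\{w_j^{-1}w_ix:i,j\in[N]\}.\tag{2}$$
This is clear for bridges of the second kind. On a bridge of the first kind, $\lambda$ is constant and nonempty. So there is a single cell $z$ such that every cell of the bridge has the form $w_j^{-1}z$, which gives (2).

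**Step 2: group.** A bridge is *marked* if its least cell is in $Y_2$. Two bridges are *close* if they have the same attachments and contain cells $x$ and $\sigma^jx$, respectively, with $|j|\le D$.

The *centre* of $Q$ is the marked bridge close to $Q$ with the smallest least cell. If there is none, the centre is $Q$ itself. A *piece* is the union of all bridges with a given centre.

The pieces partition $X$, and each has at most $(2D+1)N^2\le D^{48}$ cells. All bridges in a piece $P$ have the same attachment set $B_P$ as their centre.

Let $G_P$ be the graph formed by the vertices meeting $P$ and the edges in $P$. Number its vertices in the order of their least cells in $P$, and put $R_P=\operatorname{rep}(G_P,B_P)$.

**Step 3: choose anchors.** A cell $x$ on a heavy vertex is an *anchor* if $x\in Y_3$ or if none of $\sigma x,\dots,\sigma^Dx$ is in $Y_3$. Any $D+1$ consecutive cells on a heavy vertex include an anchor. Anchors will keep the gaps in the new adjacency lists short.

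**Step 4: rebuild.** Number the darts (oriented edges) of each $R_P$ lexicographically, starting from 1. The new map $\mathcal M'=(X',\sigma',\alpha')$ has two kinds of cell:

- $(x_P,j)$ for the $j$-th dart of $R_P$, where $x_P$ is the least cell of $P$;
- $(x,0)$ for each anchor $x$.

So a new cell is an old cell followed by a suffix of fixed length $O(\log r)$.

The involution $\alpha'$ reverses darts and fixes the cells $(x,0)$. The darts leaving a non-boundary vertex of $R_P$ form a $\sigma'$-cycle in numerical order.

For $v\in S$, obtain its new cycle by replacing each old cell $x$ on $v$ with a possibly empty *block*. The block starts with $(x,0)$ if $x$ is an anchor. If $x$ is the least cell on $v$ of its piece $P$, the block continues with the darts of $R_P$ leaving $v$, in numerical order. Vertices left without cells disappear.

**Lemma 3.** For every table and all advice, $H\preceq G(\mathcal M)$ if and only if $H\preceq G(\mathcal M')$.

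*Proof.* The graph $G(\mathcal M)$ is the union of the graphs $G_P$, and $G_P$ meets the others only in $B_P$. Replace them one at a time using Lemma 1. Deleting isolated vertices does not affect the answer. ∎

### 3.3 Some advice shrinks the map

**Lemma 4.** If the table is good and $H\not\preceq G(\mathcal M)$, then some advice gives $|X'|\le|X|/r$.

*Proof.* Put $\xi=|X|$, and assume $\xi>0$. Write $\Delta$ for total variation distance and $\mathbb E_x$ for the average over all cells. We fix the four parts of the advice in turn.

*The time $t$.* Apply Fact A with $\eta=D^{-8}$, and let $S^*$ consist of the deleted vertices together with $S_0$. Every $S^*$-bridge has at most $2D\cdot dD^{16}\le M$ cells. The permutation $\pi^*=\sigma_{S^*}$ differs from $\pi$ on at most $\xi/D^7$ cells.

Let $p_x^t$ be the endpoint distribution of $t$ random steps from $x$, using $\{1,\pi^*,\alpha\}$. Let $h_t$ be its entropy in nats, averaged over $x$. The walk stays in one $S^*$-bridge, so $0\le h_t\le\ln M$. Choose $t<T$ with
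$$h_{t+1}-h_t\le(\ln M)/T\le D^{-4}.$$
The distribution $p_x^{t+1}$ is the average of $p_{ax}^t$ over the three letters $a$, and each letter permutes $X$. Hence
$$h_{t+1}-h_t=\mathbb E_{x,a}\,\mathrm{KL}\bigl(p^t_{ax}\,\|\,p_x^{t+1}\bigr).$$
The inequalities of Pinsker and Jensen give $\mathbb E_{x,a}\Delta(p^t_{ax},p_x^{t+1})\le D^{-2}$. Since one letter is the identity, the triangle inequality gives
$$\mathbb E_x\Delta(p^t_x,p^t_{ax})\le3D^{-2}\qquad(a\in\{\pi^*,\alpha\}).$$

Let $e_x$ be the empirical distribution of $w_1x,\dots,w_Nx$. For a fixed word and a uniform starting cell, the walk is uniform at every step. So replacing $\pi$ by $\pi^*$ changes its endpoint with probability at most $T/D^7=D^{-2}$. As the table is good, $\mathbb E_x\Delta(e_x,p_x^t)\le2D^{-2}$. Allowing also for the event $\pi x\ne\pi^*x$, we obtain
$$\mathbb E_x\Delta(e_x,e_{ax})\le8D^{-2}\qquad(a\in\{\pi,\alpha\}).\tag{3}$$

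*The first seed.* The symmetric difference of $A(x)$ and $A(y)$ has size $2N\Delta(e_x,e_y)$. By (1),
$$\Pr[\lambda(x)\ne\lambda(y)]\le2D\,\Delta(e_x,e_y),\qquad \Pr[\lambda(x)=\emptyset]\le2/D.$$
By (3), the expected number of bad cells is at most $34\xi/D$. Since $|S_0|\le\xi/D$, we can fix a seed with $|S|\le35\xi/D$.

*The second seed.* Build an auxiliary graph $J$ on $S$, initially edgeless. Process the bridges in turn. If a bridge has two attachments that are not yet adjacent in $J$, add one such edge and call the bridge *exceptional*.

The graph $J$ is a minor of $G(\mathcal M)$. So it is $d$-degenerate, and there are at most $d|S|$ exceptional bridges.

Contracting the components in the exceptional bridges of the first kind gives, together with $S$, a minor on at most $(d+1)|S|$ vertices. Hence their attachment sets have total size at most $d(d+1)|S|$. Exceptional bridges of the second kind contribute at most $2d|S|$.

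Call a bridge *ordinary* if it has an attachment and is not exceptional. Its attachments form a clique in $J$, so there are at most $d+1$ of them. Order $S$ so that each vertex has at most $d$ later neighbours in $J$. Each vertex is then the first vertex of at most $2^d$ cliques.

Cut the cycles of the vertices in $S$ into at most $|S|+\xi/D$ intervals, each with at most $D$ cells. Assign each ordinary bridge to an interval that it meets on its first attachment. A *class* consists of the bridges with the same interval and the same attachments. There are at most $36\cdot2^d\xi/D$ classes. Each has at most $D$ members, and these are pairwise close.

An ordinary bridge can be a centre only if it is marked or its class has no marked member. By (1), a class of size $s$ has no marked member with probability at most $2r^2/s$. The expected number of ordinary centres is therefore at most
$$\xi/r^2+2r^2\cdot36\cdot2^d\xi/D=O_H(\xi/r^2).$$
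Distinct pieces have distinct centres. Hence some seed gives $\sum_P|B_P|=O_H(\xi/r^2)$.

*The third seed.* By (1), the expected number of anchors is at most $\xi(1/r^2+2r^2/D)=3\xi/r^2$. Fix a seed with at most this many.

Every $G_P$ excludes $H$. Lemma 1 now gives
$$|X'|\le2c\sum_P|B_P|+3\xi/r^2=O_H(\xi/r^2).$$
The implied constant is computable from $H$, so this is at most $\xi/r$ for $r\ge r_0(H)$. ∎

## 4. Proof of Theorem 1

Let $\mathcal M_0$ be the map whose cells are the darts of $G$. Its involution reverses darts, and its permutation cycles through the darts leaving each vertex.

### 4.1 Linear time

If $G$ has more than $dn$ edges, answer $H\preceq G$. Otherwise take $r=r_0(H)$ and find a good table by exhaustive search.

In each round, consider the graph on $X$ that joins $x$ to $\sigma x$ and $\alpha x$. It has maximum degree at most 3. Greedily colour it with $O_H(1)$ colours so that distinct cells at distance at most $3N$ have different colours.

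The proof of Lemma 4 applies the second part of (1) only to three kinds of set:

- the sets $A(x)$;
- the least cells of the bridges in one class;
- $D$ consecutive cells on a heavy vertex.

The cells involved in any one of these sets are at pairwise distance at most $3N$. So Lemma 4 remains true if we hash the colour of each cell in place of the cell itself. There are then only $O_H(1)$ choices of advice.

For each choice, the round takes time $O_H(|X|)$, since all walks, bridges and pieces have bounded size. Try every choice, keep the smallest resulting map, and renumber its cells.

If that map has more than $|X|/r$ cells, answer $H\preceq G$. If it is empty, answer $H\not\preceq G$. Otherwise repeat. Lemmas 3 and 4 give correctness. The sizes decrease geometrically, so the total time is $O_H(n)$. This proves (b).

### 4.2 Logarithmic space

Let $r$ be the least power of two that is at least $\max(r_0(H),(\log n)^\varepsilon)$. The absolute constant $\varepsilon>0$ is chosen at the end. Let $\ell$ be the least integer with $r^\ell\ge n^2$.

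A table and advice for $\ell$ rounds define maps $\mathcal M_0,\dots,\mathcal M_\ell$. By Lemmas 3 and 4,
$$H\not\preceq G\iff\mathcal M_\ell\text{ is empty for some table and advice.}\tag{4}$$

Cells have length $O(\log n+\log r)=r^{O(1)}$. So a bit position in a cell takes $O(\log r)$ bits, as does the advice for one round. We enumerate all tables and advice sequences. It remains to test whether $\mathcal M_\ell$ is empty, without storing the maps.

**Tags.** Give each vertex a *tag*. An input vertex $v$ has tag $(0,v)$. In each round, the vertices of $S$ keep their tags. A new vertex of $\mathcal M_i$ gets the tag $(i,x)$, where $x$ is its least cell. Pad all tags to a common length. Distinct vertices of a map have distinct tags.

**Memory.** Besides the table and the advice, we use:

- a *pebble* register holding one cell;
- a shared vector $\tau\in\mathbb F_p^s$, where $s=r^{C_0}$ for a large absolute constant $C_0$, and $p$ is a prime with $s+1<p\le2s+2$;
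- shared scratch space, whose content is never needed across a recursive call;
- a stack of private variables.

The *level-$i$ routines* start with the pebble on a cell $x$ of $\mathcal M_i$. They either move it to $\sigma x$, $\sigma^{-1}x$ or $\alpha x$, or return a requested bit of the tag of its vertex without moving it. They must work for every initial value of $\tau$ and restore that value.

At level 0, these routines use the input and $O(\log n)$ scratch space. We build the routines of level $i+1$ from those of level $i$.

Call a procedure *local* if it uses $O(\log r)$ private bits, may call level-$i$ routines, works for every initial $\tau$, and restores both $\tau$ and the pebble. Nesting local procedures to a bounded depth gives a local procedure.

**Lemma 5** (after Cook and Mertz [10]). Suppose a local procedure computes any requested bit of $z\in\{0,1\}^s$. If $F:\{0,1\}^s\to\{0,1\}$ is computable in space polynomial in $s$, then $F(z)$ can be computed locally, using scratch space polynomial in $s$.

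*Proof.* The multilinear extension
$$\widetilde F(u)=\sum_{y\in\{0,1\}^s}F(y)\prod_j\bigl(u_jy_j+(1-u_j)(1-y_j)\bigr)$$
can be evaluated in scratch space without recursive calls. The polynomial $a\mapsto\widetilde F(z+a\tau)$ has degree at most $s$. Its finite difference of order $s+1$ vanishes, so
$$F(z)=\sum_{a=1}^{s+1}(-1)^{a+1}\binom{s+1}{a}\widetilde F(z+a\tau).$$

For each $a$, proceed as follows.

1. Multiply the shared vector by $a$.
2. For each $j$, compute $z_j$ and add it to coordinate $j$. The call that computes $z_j$ restores whatever vector it finds.
3. Evaluate $\widetilde F$ on the shared vector and update a private running sum.
4. Recompute and subtract each $z_j$, and divide by $a$.

This restores $\tau$. Only $a$, $j$ and the running sum must be kept across calls. ∎

The function $F$ may also depend on $H$ and on $O(\log r)$ private bits. Outputs of length $O(\log r)$ are obtained one bit at a time.

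**Addresses.** An *address* is a product of a bounded number of factors of the forms $\alpha$, $\sigma^j$ with $|j|\le D+1$, and $w_j^{\pm1}$. The bound is an absolute constant. An address takes $O(\log r)$ bits and names a cell relative to the pebble.

We can move the pebble along an address and back along its inverse. The only issue is that a step $\pi^{\pm1}$ requires testing whether the current vertex is heavy. For this, compare the current cell $y$ with $\sigma^jy$ for each $1\le j\le D$. Do so one bit at a time, moving back and forth between the two cells.

We can therefore read any bit of an addressed cell or of its tag. So we can locally compare addressed cells, test whether they lie on the same vertex, and test membership in $Y_1,Y_2,Y_3$. We can also loop over addresses and count.

**The round is local.** The following computations on addressed cells are local, in turn.

1. *Badness, membership in $S$, and being an anchor.* To test $(z,j)\in A(y)$, count the indices $j'$ with $w_{j'}y=z$. Badness then needs only a bounded number of nested loops. A vertex that is not heavy has at most $D$ cells to check.

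2. *Whether two cells lie in the same bridge.* The bridge of $y$ is contained in the list of $N^2+2$ addressed cells given by (2). Equality, and adjacency under $\sigma_S$ or $\alpha$, are local relations on this list. Apply Lemma 5 to compute connectivity from these bits.

3. *Least cells of bridges, marking, closeness, centres, and whether two cells lie in the same piece.* These need only bounded nestings of loops and the preceding tests. Attachment sets are compared using tags.

4. *The structure of $R_P$ for the piece $P$ containing $y$.* Every cell of $P$ is reached from $y$ through the centre, by three moves from (2) and two powers of $\sigma$. So $P$ is contained in a list of $r^{O(1)}$ addressed cells. On this list, the following are local: membership in $P$, lying on $S$, equality, order, the $\alpha$-relation, and lying on the same vertex. By Lemma 1, these bits determine $R_P$ in polynomial space. Lemma 5 therefore gives:
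   - the number of darts and the reverse of a given dart;
   - the first, last, next and previous darts leaving a given vertex;
   - whether the tail of a dart is in $B_P$;
   - addresses of $x_P$ and of the least cell of $P$ on any given boundary vertex.

In particular, given an old cell $x$ and a suffix $j$, we can test locally whether $(x,j)$ is a new cell.

**The routines of level $i+1$.** To move from $(x,j)$, first transfer $j$ from the pebble to private memory. Compute an address of $x'$ and the suffix $j'$, where $(x',j')$ is the destination. Then move to $x'$ and append $j'$.

Item 4 and the anchor test determine the destination, except when a $\sigma'^{\pm1}$-step leaves a block. In that case, scan the old cycle for the next nonempty block in the required direction. This takes at most $D+1$ steps. On a heavy vertex we meet an anchor, and on any other vertex we at worst return to the starting block.

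To read the tag of a vertex of $S$, visit an old cell on it and call the level-$i$ routine. The tag of a new vertex is read from $i+1$, the cell $x_P$, and the number of its first dart. In both cases, restore the pebble to $(x,j)$ afterwards.

Each level thus adds $O(\log r)$ bits to the stack. To test whether $\mathcal M_\ell$ is empty, enumerate all strings of the appropriate length. For each, check its successive prefixes for membership in $\mathcal M_0,\dots,\mathcal M_\ell$.

**Total space.** The stack, advice, pebble, enumerated string and level-0 routines use $O(\log n+\ell\log r)=O(\log n+\log r)$ bits.

The table, $\tau$ and the remaining scratch space use $O(r^{C_1})$ bits. The constant $C_1$ depends on neither $H$ nor $\varepsilon$. This is because $|V(H)|\le r$, and because Lemma 5 is applied only to relations between cells, never to the strings naming them.

Choose $\varepsilon=1/C_1$. The total space is then $f(H)+O(\log n)$, with an absolute implied constant. By (4), this proves (a). ∎

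## 5. Disjoint paths

For $Z\subseteq V(G)$, the *profile* of $(G,Z)$ is the set of partitions of $Z$ whose parts extend to pairwise disjoint connected vertex sets. Disjoint Paths asks whether a given partition into pairs belongs to the profile.

### 5.1 Two lemmas

**Lemma 6.** For fixed $q$ and $|Z|$, the profile of a $K_q$-minor-free graph can be computed in logarithmic space, and also in linear time.

*Proof.* Let $Z=\{z_1,\dots,z_s\}$, and increase $q$ so that $q\ge\max(s,3)$. Call a graph $J$ on $Z$ *rooted in $G$* if it has a model in which the branch set of each $z_i$ contains $z_i$. A partition belongs to the profile exactly when some forest whose components are its parts is rooted in $G$. So it suffices to test whether a given $J$ is rooted in $G$.

Form $G^+$ by attaching at each $z_i$ a clique $Q_i$ of order $q+i$, whose other vertices are new. Form $J^+$ from $J$ in the same way. We claim that $J$ is rooted in $G$ if and only if $J^+\preceq G^+$. Theorem 1 then finishes the proof.

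The forward direction is clear. Conversely, take a model of $J^+$. The model of its $i$-th clique restricts to a model in one 2-connected block of $G^+$. Since $K_q\not\preceq G$, this block is some $Q_j$ with $j\ge i$. No $Q_j$ is large enough to serve two cliques, so $j=i$ for every $i$.

Each branch set of the $i$-th clique therefore contains exactly one vertex of $Q_i$. Those not containing $z_i$ are singletons with no neighbour outside $Q_i$. Hence the branch sets containing $z_1,\dots,z_s$ lie in $G$ and realize all edges of $J$. ∎

Call a set $C$ disjoint from $Z$ *replaceable* if $G[C\cup\partial C]$ has a clique model rooted at $\partial C$.

**Lemma 7.**

- (i) Suppose $C$ minimizes $j=|\partial C|$ among the sets disjoint from $Z$ that hold a clique model $\mu$. If $\mu$ has at least $g(j)+j$ branch sets, then $C$ is replaceable.
- (ii) Take pairwise disjoint, pairwise nonadjacent replaceable sets. Obtain $G'$ by deleting each such set $C$ and making $\partial C$ a clique. Then $G'$ has the same profile on $Z$ as $G$. Moreover, $G'$ has a model in $G$ in which the branch set of each $v$ consists of $v$ and vertices from deleted sets adjacent to $v$.

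*Proof.* (i) At least $g(j)$ branch sets lie in $C$. Apply Fact C to them in $G[C\cup\partial C]$, with roots $\partial C$. A subset of $C$ has the same neighbours there as in $G$, so the hypothesis follows from minimality.

(ii) The rooted clique models combine into the stated model of $G'$. So disjoint connected sets in $G'$ lift to $G$. Conversely, a connected set of $G$ that meets $Z$ remains connected when restricted to $G'$, because every $\partial C$ is a clique. ∎

### 5.2 Proof of Theorem 2(a)

Let $Z$ be the set of $2k$ terminals. In this subsection, the sets named $A$, $A'$, $C$ and $C'$ are disjoint from $Z$.

Say that $G$ is *$(j,t)$-clean* if no set $A$ with $|\partial A|<j$ has $K_t\preceq G[A]$. Every graph is $(0,1)$-clean. A $(2k+1,t)$-clean graph excludes $K_{t+2k}$, as one sees by taking $A=V(G)\setminus Z$.

Logspace maps are closed under composition. So it suffices to apply the next lemma $2k+1$ times and then use Lemma 6.

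**Lemma 8.** Fix $j\ge0$ and $t\ge1$, and put $u=t+2j+g(j)$. A $(j,t)$-clean graph can be transformed in logarithmic space into a $(j+1,u)$-clean graph with the same profile on $Z$.

*Proof.* By cleanness, a set holding a $K_u$-model $\mu$ has at least $j$ neighbours. Call it *$\mu$-tight* if it has exactly $j$.

The $\mu$-tight sets are closed under union and intersection. Indeed, let $A$ and $A'$ be $\mu$-tight. Since $u>2j$, some branch set avoids $\partial A\cup\partial A'$, and so lies in $A\cap A'$. Thus $A\cap A'$ and $A\cup A'$ hold $\mu$. Both are tight by submodularity:
$$|\partial(A\cap A')|+|\partial(A\cup A')|\le|\partial A|+|\partial A'|=2j.$$

Call a set *rich* if it is connected, has at most $j$ neighbours, and contains an entire $K_u$-model. Let $C\ne C'$ be inclusion-maximal rich sets, and let $\mu$ be any $K_u$-model in $C$.

The set $C'$ does not hold $\mu$, since otherwise $C\cup C'$ would be $\mu$-tight and connected, hence rich. So any branch set avoiding $\partial C'$ lies in
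$$A=C\setminus(C'\cup\partial C').$$
Thus $A$ holds $\mu$. Symmetrically, $A'=C'\setminus(C\cup\partial C)$ holds a $K_u$-model. We have
$$\partial A\subseteq(\partial C\setminus C')\cup(\partial C'\cap C),\qquad \partial A'\subseteq(\partial C'\setminus C)\cup(\partial C\cap C').$$
Hence $|\partial A|+|\partial A'|\le2j$, and $A$ is $\mu$-tight.

Define the *core* of a maximal rich set $C$ by
$$C^\circ=C\setminus\bigcup_{C'\ne C}(C'\cup\partial C'),$$
where $C'$ ranges over the maximal rich sets. By closure under intersection, $C^\circ$ is $\mu$-tight for **every** $K_u$-model $\mu$ in $C$.

The cores are replaceable by Lemma 7(i). By definition, they are pairwise disjoint and nonadjacent. Apply Lemma 7(ii) to all of them to obtain $G'$.

Suppose $G'$ is not $(j+1,u)$-clean. Then some set $A$ with at most $j$ neighbours in $G'$ contains a $K_u$-model of $G'$. Add to $A$ all cores adjacent to it. The resulting set has at most $j$ neighbours in $G$, because the neighbours of each added core form a clique of $G'$ that meets $A$.

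By Lemma 7(ii), this enlarged set contains a $K_u$-model $\mu$ of $G$ in which every branch set contains a vertex of $G'$. Its component containing $\mu$ is rich, so it lies in a maximal rich set $C$. Then $C^\circ$ contains a whole branch set of $\mu$. This is impossible, since $C^\circ$ contains no vertex of $G'$.

Finally, a rich set is a component left after deleting at most $j$ vertices, so at most $j+1$ vertices describe it. Reingold's algorithm tests membership in it, and Theorem 1(a) tests richness. Looping over these descriptions computes the maximal rich sets, their cores and $G'$ in logarithmic space. ∎

### 5.3 Proof of Theorem 2(b)

We first note a replacement property. Suppose $P$ and $P'$ have the same profile on a common boundary $B$. Then $F\cup P$ and $F\cup P'$ have the same profile on every subset of $V(F)$.

To see this, take disjoint connected sets realizing a partition in $F\cup P$. Consider the components of their restrictions to $P$. Each component meets $B$. These components, with singletons for the unused vertices of $B$, define a partition in the profile of $(P,B)$. Realize that partition in $P'$ instead.

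Put $\kappa=2k+1$. For each possible profile on fewer than $\kappa$ labelled vertices, fix one graph having it, called its *gadget*. There are finitely many gadgets. Let $\gamma$ bound their numbers of vertices.

Apply Fact D to $G$ with a clique added on the terminals. Root the decomposition at a bag containing all terminals. For a non-root node $v$, let $Z_v$ be the intersection of its bag with its parent's bag. At the root, let $Z_v$ be the terminal set. Always $|Z_v|<\kappa$.

Assign each original edge to the highest bag containing both ends. Let $G_v$ consist of the vertices and assigned edges in the subtree of $v$. We compute the profiles of $(G_v,Z_v)$ from the leaves upwards.

Consider a node $v$ with bag $\beta$. Replace the graph of each child by its gadget, and call the result $\widehat G$. It has the same profile on $Z_v$ as $G_v$. The graphs $\widehat G$ have total size $O_k(n+m)$, so it suffices to process each in linear time. They have two useful properties.

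1. *A vertex set containing fewer than $\kappa$ vertices of $\beta$ induces no $K_{\kappa+\gamma}$ minor.* This holds because every component of $\widehat G-\beta$ has at most $\gamma$ vertices.

2. *If $C\subseteq V(\widehat G)\setminus Z_v$ and $|\partial C|<\kappa$, then $|\beta\cap C|<\kappa$ or $|\beta\setminus C|<\kappa$.* Indeed, make the same replacements in the whole graph, including the terminal clique. By the replacement property, any two disjoint $\kappa$-subsets of $\beta$ are still joined by $\kappa$ disjoint paths. The set $C$ has the same neighbours there as in $\widehat G$.

Put $u=g(\kappa)+2\kappa+\gamma$, and test whether $K_u\preceq\widehat G$ using Theorem 1(b). If not, apply Lemma 6.

Otherwise let $\mu$ be a $K_u$-model, which we do not need to compute. Fix $U\subseteq\beta$ of size $\min(|\beta|,2\kappa)$. For every $C$ as in property 2, we claim
$$C\text{ holds }\mu\iff|\beta\cap C|\ge\kappa\iff|U\cap C|\ge\kappa.$$
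At least $\kappa+\gamma$ branch sets avoid $\partial C$. They all lie inside $C$ if $C$ holds $\mu$, and all outside otherwise. Properties 1 and 2 therefore give the first equivalence. The second follows from property 2 and the choice of $U$.

For each $\kappa$-subset $U'$ of $U\setminus Z_v$, find a set $C\supseteq U'$ disjoint from $Z_v$ that minimizes $|\partial C|$. This is a minimum vertex cut of value at most $|Z_v|<\kappa$, so augmenting paths find it in linear time. Some such $U'$ exists, because $V(\widehat G)\setminus Z_v$ holds $\mu$.

Take the best $C$ found. By the claim, it minimizes $|\partial C|$ among all sets disjoint from $Z_v$ that hold $\mu$. By Lemma 7, deleting $C$ and making $\partial C$ a clique preserves the profile.

The resulting graph excludes $K_u$. Indeed, deleting $\partial C$ and $\beta\setminus C$ removes fewer than $2\kappa$ vertices and leaves components of order at most $\gamma$. Lemma 6 computes its profile in linear time.

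The profile at the root answers the instance. ∎
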